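# Directed vs. Undirected Cascades: A Parameterized Approximation Scheme for Influence Maximization

Claude

*Autonomous unpublished manuscript*

## Abstract

Influence Maximization asks for $k$ seeds that maximize the expected size of a random cascade in a network. In the independent cascade model, Kempe, Kleinberg, and Tardos [KDD'03] obtained the ratio $1-1/e-\varepsilon$. On directed graphs this is optimal under Gap-ETH, even in time $f(k)n^{O(1)}$. On undirected graphs, Khanna and Lucier [SODA'14] improved the ratio by a small constant and showed that the problem is APX-hard. We ask how well the undirected problem can be approximated when $k$ is a parameter.

We show that every ratio below one is attainable. Our randomized algorithm finds $k$ seeds of influence at least $(1-\varepsilon)\mathsf{OPT}$ in time $f(k,\varepsilon)n^{O(1)}$. It works on every undirected graph, with arbitrary edge probabilities and vertex weights. The algorithm computes a set of candidates that contains a near-optimal solution and whose size depends only on $k$ and $\varepsilon$.

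The proof combines the recently established Kozma–Nitzan gluing inequality with an exploration procedure. The procedure makes sampled vertices either almost surely connected to a terminal set or certainly disconnected from it, and leaves other connection probabilities almost unchanged.

## 1 Introduction

In the independent cascade model, each newly activated vertex has one chance to activate each neighbor, and succeeds with a probability attached to the edge. The *influence* $\sigma(S)$ of a seed set $S$ is the expected weight of the vertices that eventually become active. Kempe, Kleinberg, and Tardos [KKT03] proved that $\sigma$ is monotone and submodular, so the greedy algorithm is a $(1-1/e-\varepsilon)$-approximation.

For directed graphs this ratio is final. The problem contains Maximum Coverage, and under (randomized) Gap-ETH no constant ratio above $1-1/e$ is achievable in time $f(k)n^{O(1)}$ [CGK+19, Man20].

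**The undirected case.** Many networks are symmetric. Here a cascade is the same as bond percolation: each edge $e$ is open independently with probability $p_e$, and the seeds activate their open components.

> **Undirected Influence Maximization**  **Parameter:** $k$
>
> **Input:** An undirected graph $G=(V,E)$, rational probabilities $(p_e)_{e\in E}$, weights $w:V\to\mathbb Q_{\ge0}$, and an integer $k\ge1$.
>
> **Output:** A set $S$ of at most $k$ vertices maximizing $\sigma(S)$, the expected weight of the vertices joined to $S$ by open paths.

We write $\mathsf{OPT}$ for the optimum and $\|G\|$ for the encoding length of the instance. Khanna and Lucier [KL14] showed that greedy achieves $1-1/e+c$ for some constant $c>0$. The problem is also APX-hard [KL14, ST19]. To our knowledge, no better ratio was known even in time $f(k)\|G\|^{O(1)}$. In particular, it was open whether the problem has an *efficient parameterized approximation scheme* (EPAS), that is, a $(1-\varepsilon)$-approximation running in time $f(k,\varepsilon)\|G\|^{O(1)}$.

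> **This paper (informal).** Symmetry of the edges is enough for an EPAS. No assumption on the topology or on the probabilities is needed, and no extra seed is used.

**Main algorithmic result.**

**Theorem 1.1.** *There are computable functions $f$ and $N$ and a randomized algorithm with the following guarantee. Given an instance of Undirected Influence Maximization and $\varepsilon\in(0,1)$, it runs in time $f(k,\varepsilon)\|G\|^{O(1)}$ and outputs sets $S\subseteq R\subseteq V$ with $|S|\le k$ and $|R|\le N(k,\varepsilon)$. With probability at least $9/10$,*
$$\sigma(S)\ge(1-\varepsilon)\,\mathsf{OPT}.$$

Our $f$ is a tower of exponentials of height $\mathrm{poly}(k/\varepsilon)$, so the theorem classifies the problem and does not give a practical algorithm. Under standard assumptions, the running time cannot be polynomial in either parameter. For $k$ this follows from APX-hardness, and for $1/\varepsilon$ from Proposition 3.1.

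| Graphs | Ratio | Running time | Reference |
|---|---|---|---|
| directed | $1-1/e-\varepsilon$ | polynomial | [KKT03] |
| directed | $1-1/e+\varepsilon$ | not in $f(k)\,\mathrm{poly}$, under Gap-ETH | [CGK+19, Man20] |
| undirected | $1-1/e+c$ | polynomial | [KL14] |
| undirected | $1-\varepsilon$ | $n^{k}\,\mathrm{poly}$ | enumeration |
| undirected | $1-\varepsilon$ | $f(k,\varepsilon)\,\mathrm{poly}$ | **Theorem 1.1** |

**Technical novelty and comparison with previous work.**

*Coverage algorithms.* Influence is a coverage function whose elements are pairs of a vertex and a percolation outcome. Maximum Coverage has an EPAS at bounded VC-dimension [BKL12], but here the VC-dimension is unbounded already for stars. We borrow two ideas from work on covering. The first is to exchange an optimal seed for a high-value candidate of small overlap, as Marx [Mar08] does for Maximum Vertex Cover. The second is to bound a greedily built sequence by excluding long ladder-like patterns, as in Fabiański et al. [FPST19].

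*Percolation.* We use two known inequalities as black boxes. One is Gladkov's three-point inequality [Gla24]. The other is the linear form of the gluing inequality conjectured by Kozma and Nitzan [KN24] and proved in 2026 (see [Bla26, Gou26, JLS26]). Applied directly, the gluing inequality loses a constant factor. Our main contribution is an exploration that removes this loss, together with a computable certificate that a vertex can be discarded.

**Organization.** Section 2 outlines the proof, and Section 3 gives the lower bound. Section 4 fixes notation and states the two inequalities. Section 5 analyzes the exploration and Section 6 the certificates. Section 7 proves Theorem 1.1, and Section 8 lists open questions. Further related work is in the appendix.

## 2 Technical Overview

The marginal value of a seed is its own influence minus its *overlap* with the other seeds. We scan the vertices by decreasing influence and collect candidates in a set $R$. A vertex $o$ may be discarded if, for every set $S$ of other seeds, some earlier candidate overlaps $S$ at most slightly more than $o$ does. We must recognize this situation without enumerating $S$, and we must keep $R$ small.

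If $R$ becomes large, Ramsey's theorem gives a large subset in which all pairs have almost the same connection probability $t$. There are two cases.

**Small $t$.** By Gladkov's inequality the members of the subset hardly overlap one another. Hence no $S$ overlaps many of them, and they can replace every vertex that has not yet been scanned.

**Large $t$.** We show that a late member $o$ of the subset should have been discarded in favor of a set $X$ of earlier members. Overlap with $S$ is the expectation of an increasing function of a cluster. The gluing inequality therefore bounds the overlap of $o$ from below by $\mathbb P(o\leftrightarrow X)$ times the least overlap in $X$.

The factor $\mathbb P(o\leftrightarrow X)$ is the obstacle. For leaves of a star with edge probability $1/2$ it is about $1/2$, although the leaves are interchangeable. In this example the remedy is to reveal the edges at a few leaves. Some become worthless, and the rest become perfect copies of the center.

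We do the same in a general graph. We sample vertices of $X$ and explore their clusters, stopping as soon as a connection to the rest of $X$ is almost certain. This barely changes the connection probabilities among the unexplored candidates (Lemma 5.2).

In the conditioned graph, the gluing inequality gives a lower bound on overlap that is linear in a few connection probabilities and nearly tight on the sample. If $o$ has the same connection probabilities as an average sampled vertex, the bound transfers to $o$. This condition does not involve $S$, and it can be tested by simulation.

## 3 The Boundary for the Dependence on the Accuracy

**Proposition 3.1.** *Unless W[1] has randomized FPT algorithms, Undirected Influence Maximization has no $(1-\varepsilon)$-approximation running in time $f(k)(\|G\|/\varepsilon)^{O(1)}$, even with unit weights and equal probabilities.*

*Proof.* Independent Set is W[1]-hard on regular graphs [Cai08]. Let $G$ be $d$-regular with $d\ge1$ and $n\ge k$ vertices. Give every edge probability $p=1/(2n|E|^2)$. Suppose $|S|=k$ and $S$ spans $e(S)$ edges. Separating the outcomes with zero, one, and at least two open edges gives
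$$\sigma(S)=k+p(1-p)^{|E|-1}\bigl(dk-2e(S)\bigr)+\rho,\qquad 0\le\rho\le n|E|^2p^2=p/2 .$$
Let $Q=k+p(1-p)^{|E|-1}dk$, and note that $(1-p)^{|E|-1}\ge1/2$. If $G$ has an independent set of size $k$, then $\mathsf{OPT}\ge Q$. Otherwise $\mathsf{OPT}\le Q-p/2$. To distinguish the cases, run the approximation with $\varepsilon=p/(4n)$ and estimate the influence of its output within $p/10$ by sampling. ∎

## 4 Notations and Preliminaries

### 4.1 Percolation and influence

Let $n=|V|$, and let $\omega$ be the random configuration of open edges. The *cluster* $C_v$ is the vertex set of the open component of $v$, and $C_U=\bigcup_{v\in U}C_v$. We write $v\leftrightarrow U$ if $C_v\cap U\ne\emptyset$, and $\tau(u,v)=\mathbb P(u\leftrightarrow v)$.

Thus $\sigma(U)=\mathbb E\,w(C_U)$. Put $\Lambda=\max_v\sigma(\{v\})$, which we may assume is positive. Then $\Lambda\le\mathsf{OPT}$, $\sigma(U)\le|U|\Lambda$, and $w(V)\le n\Lambda$.

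A *cluster function* is a map $F:2^V\to\mathbb R_{\ge0}$ that is nondecreasing under inclusion. The *value* of $v$ is $\bar F(v)=\mathbb E\,F(C_v)$. The *overlap* $\mathrm{ov}(v,S)$ is the value of $v$ for the cluster function $F_S(C)=w(C)\mathbf 1[C\cap S\neq\emptyset]$. For all $v$ and $S$,
$$\sigma(S\cup\{v\})=\sigma(S)+\sigma(\{v\})-\mathrm{ov}(v,S).\tag{1}$$

### 4.2 States

A *state* $s$ declares some edges open and some closed. The product measure $\mathbb P_s$ is obtained by setting their probabilities to $1$ and $0$, respectively. A subscript $s$ always refers to this measure. If a procedure reveals edges of $\omega$ adaptively and stops in state $s$, then the conditional law of $\omega$ is $\mathbb P_s$. In particular, $\mathbb E[\mathbb E_s\Phi]=\mathbb E\Phi$ for every function $\Phi$ of $\omega$.

### 4.3 Cluster vectors

Consider the pairs $(\omega,K)$ in which $K$ is a cluster of $\omega$, and give each pair mass $\mathbb P(\omega)$. For $U\subseteq V$, let $\phi(U)$ be the function $\mathbf 1[K\cap U\neq\emptyset]$ on these pairs. In the associated $L^2$ space,
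$$\langle\phi(v),\phi(U)\rangle=\mathbb P(v\leftrightarrow U),\qquad\|\phi(U)\|^2\le|U|.\tag{2}$$
With masses $\mathbb P(\omega)w(K)$ instead, we get
$$\langle\phi(v),\phi(U)\rangle_w=\mathrm{ov}(v,U),\qquad\|\phi(U)\|_w^2=\sigma(U).\tag{3}$$

### 4.4 Two percolation inequalities

**Proposition 4.1** ([Gla24, Theorem 1.1]). *For all vertices $a,b,c$,*
$$\mathbb P(a\leftrightarrow b,\ a\leftrightarrow c)^2\le8\,\tau(a,b)\tau(a,c)\tau(b,c).$$

The cited statement is for distinct vertices. It is trivial when two of them coincide.

For a list $b_1,\dots,b_q$ of vertices, write $B_j=\{b_1,\dots,b_j\}$ and
$$h_j(v)=\mathbb P(v\leftrightarrow b_j\mid b_j\nleftrightarrow B_{j-1})=\frac{\mathbb P(v\leftrightarrow B_j)-\mathbb P(v\leftrightarrow B_{j-1})}{\mathbb P(b_j\nleftrightarrow B_{j-1})}.\tag{4}$$
The matrix $H=(h_j(b_i))_{i,j}$ is lower triangular with unit diagonal.

**Proposition 4.2** (Gluing inequality; [Gou26, Theorem 2], also [JLS26, Proposition 2]). *Suppose that $0<p_e<1$ for all $e$ and that $b_1,\dots,b_q$ are distinct. Let $(-c_1,\dots,-c_{q-1},1)$ be the last row of $H^{-1}$. Then all $c_j\ge0$, their sum is $\mathbb P(b_q\leftrightarrow B_{q-1})$, and every cluster function satisfies*
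$$\bar F(b_q)\ge\sum_{j<q}c_j\bar F(b_j).$$

**Corollary 4.3.** *If $\tau(x,x')\ge t>0$ for all $x,x'\in X$, then $\sigma(X)\le\Lambda/t$.*

*Proof.* Fix $x\in X$. For $u\notin X$, apply Proposition 4.2 to the list of $X$ followed by $u$, with $F(C)=\mathbf 1[x\in C]$. This gives $\tau(u,x)\ge\mathbb P(u\leftrightarrow X)\min_{x'\in X}\tau(x',x)$. The inequality extends to all $p_e\in[0,1]$ by continuity, and it is trivial for $u\in X$. Multiply by $w(u)$ and sum over $u$. ∎

## 5 Lonely Terminals and Stable Exploration

Fix a set $X$ of $m$ *terminals*. A vertex $u$ is *lonely* if $u\nleftrightarrow X\setminus\{u\}$. Let $I_u$ be the indicator of this event, and let $J=\sum_{x\in X}I_x$. Distinct lonely terminals have disjoint clusters.

### 5.1 The number of lonely terminals

The next proof decomposes a covariance along an exploration, as is usual in decision-tree arguments [OSSS05, Gla24].

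**Lemma 5.1.** *For every vertex $u$, $\mathrm{Cov}(I_u,J)\le4(1-\mathbb E I_u)$. In particular, $\mathrm{Var}\,J\le4m$.*

*Proof.* Explore $C_u$ one edge at a time. Each step reveals an edge $e=xy$, where $x$ has been reached from $u$ and $y$ has not. The conditional expectations of $I_u$ and $J$ are martingales, and $I_u$ is determined at the end. So $\mathrm{Cov}(I_u,J)$ is the expected sum of the conditional covariances of their increments.

Fix a step. Let $\mathbb P_0$ and $\mathbb P_1$ be the conditional measures with $e$ closed and open. Let $\mu_i$ and $J_i$ be the expectations of $I_u$ and $J$ under $\mathbb P_i$. Then $\mu_0\ge\mu_1$, and the step contributes
$$p_e(1-p_e)(\mu_0-\mu_1)(J_0-J_1).$$
We may assume $\mu_0>0$. Let $\mathcal E$ be the event that $y\leftrightarrow X\setminus\{u\}$ and $y\nleftrightarrow u$. Opening $e$ lowers $J$ by at most two, and changes it only on $\mathcal E$. Hence $J_0-J_1\le2\mathbb P_0(\mathcal E)$.

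Opening $e$ changes $I_u$ exactly when $\mathcal E$ holds and $u$ is lonely. Condition on any value of $C_y$ for which $\mathcal E$ holds. The edges with no endpoint in $C_y$ keep their law, and $u$ can use no others. So $u$ is lonely with conditional probability at least $\mu_0$. Therefore $\mu_0-\mu_1\ge\mu_0\mathbb P_0(\mathcal E)$, and the step contributes at most
$$2p_e(1-p_e)(\mu_0-\mu_1)^2/\mu_0.\tag{5}$$

Let $\psi(x)=x\ln(1/x)$, with $\psi(0)=0$. On $(0,\mu_0]$ we have $\psi''\le-1/\mu_0$. Hence (5) is at most four times the expected decrease, in this step, of $\psi$ applied to the conditional expectation of $I_u$. Since $\psi(0)=\psi(1)=0$, summing over the steps gives
$$\mathrm{Cov}(I_u,J)\le4\psi(\mathbb EI_u)\le4(1-\mathbb EI_u).$$
Summing over $u\in X$ bounds the variance. ∎

### 5.2 The exploration

Fix an integer *scale* $r\ge14$. Assume $m=r^{100r}$, and put $\ell=r^{10}$. We also fix a deterministic *table* $\mathrm{est}$ such that
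$$|\mathrm{est}(s,v,U)-\mathbb P_s(v\leftrightarrow U)|\le1/r\qquad\text{for all }s,v,U.$$
Section 7 shows how to obtain one. A terminal $a$ is *anchored in $s$* if $\mathrm{est}(s,a,X\setminus\{a\})>1-2/r$.

> **Procedure** $\mathtt{Explore}(X,r)$
>
> Draw $a_1,\dots,a_\ell\in X$ uniformly, independently of each other and of $\omega$. Start from the empty state $s$. For $i=1,\dots,\ell$:
>
> 1. Set $B=\{a_i\}$.
> 2. While $a_i$ is not anchored in $s$ and some edge leaving $B$ is not declared closed, take the first such edge. Record its status in $s$, and add its other endpoint to $B$ if it is open.
> 3. Call round $i$ *successful* if $a_i$ is now anchored.
>
> Return $a_1,\dots,a_\ell$, the final state $s$, and the set $A\subseteq[\ell]$ of successful rounds.

The procedure has three properties.

- **(P1)** Whenever an iteration of Step 2 starts, $a_i$ is lonely with conditional probability at least $1/r$.
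- **(P2)** At the end of a successful round, $a_i$ is lonely with conditional probability at most $3/r$.
- **(P3)** After an unsuccessful round, $a_i$ is lonely.

The first two follow from the accuracy of the table. For (P3), the cluster of $a_i$ is fully known, and the conditional probability that $a_i$ is lonely is positive.

**Lemma 5.2** (Stability). *The final state $s$ satisfies, for all $u,v\in V$,*
$$\mathbb E\,|\sigma_s(X)-\sigma(X)|\le\frac{10r^{11}}{m}\,\sigma(X),\qquad\mathbb E\,|\tau_s(u,v)-\tau(u,v)|\le\frac{4r^{11}}{\sqrt m}.$$

*Proof.* We first analyze one round. Let $\mathbb P$ denote the product measure at its start, $a$ its terminal, and $s'$ the state at its end. Let $\Phi$ be an increasing function of $\omega$. For $B\subseteq V$, obtain $\omega^B$ by closing every edge with an endpoint in $B$, and define the *deletion loss*
$$g(B)=\mathbb E\Phi(\omega)-\mathbb E\Phi(\omega^B).$$
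This is a deterministic, nonnegative and nondecreasing function of $B$.

**Reduction to the deletion loss.** Fix $a$. Let $B^-$ be the set $B$ at the start of the last iteration of Step 2, or $\emptyset$ if there is no iteration. Every edge revealed in the round has an endpoint in $B^-$. Hence $\mathbb E_{s'}\Phi\ge\mathbb E\Phi-g(B^-)$. Since $\mathbb E_{s'}\Phi-\mathbb E\Phi$ has mean zero,
$$\mathbb E\,|\mathbb E_{s'}\Phi-\mathbb E\Phi|\le2\,\mathbb E\,g(B^-).$$
Let $\lambda\ge0$. We have $g(B^-)>\lambda$ exactly when some iteration starts with $g(B)>\lambda$. Apply (P1) at the first such iteration. Since $B\subseteq C_a$,
$$\mathbb P\bigl(g(C_a)>\lambda,\ I_a=1\bigr)\ge\mathbb P\bigl(g(B^-)>\lambda\bigr)/r.$$
Integrating over $\lambda$ yields
$$\mathbb E\,|\mathbb E_{s'}\Phi-\mathbb E\Phi|\le2r\,\mathbb E[g(C_a)I_a].\tag{6}$$

**Summing over the terminals.** The cluster $C_a$ determines $I_a$. Given $C_a$, the edges with no endpoint in it keep their law. Thus $\mathbb E[g(C_a)I_a]=\mathbb E\Phi\cdot\mathbb EI_a-\mathbb E[\Phi(\omega^{C_a})I_a]$, and
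$$\sum_{a\in X}\mathbb E[g(C_a)I_a]=-\mathrm{Cov}(\Phi,J)+\mathbb E\sum_{a\in X}I_a\bigl(\Phi(\omega)-\Phi(\omega^{C_a})\bigr).\tag{7}$$

First let $\Phi=w(C_X)$. By Lemma 5.1,
$$-\mathrm{Cov}(\Phi,J)=\sum_{u\notin X}w(u)\,\mathrm{Cov}(I_u,J)\le4\sigma(X).$$
The last sum in (7) is at most $\sum_aI_aw(C_a)\le w(C_X)$. So (7) is at most $5\sigma(X)$.

Next let $\Phi=\mathbf 1[u\leftrightarrow v]$. Since $\mathrm{Var}\,\Phi\le1/4$, Cauchy–Schwarz and Lemma 5.1 give $-\mathrm{Cov}(\Phi,J)\le\sqrt m$. The last sum in (7) is at most one, since a nonzero term requires $u\in C_a$. So (7) is at most $2\sqrt m$.

Now average (6) over $a\in X$. One round changes $\sigma(X)$ by at most $10r\sigma(X)/m$ and $\tau(u,v)$ by at most $4r/\sqrt m$, in expected absolute value. Sum over the $\ell$ rounds, using that $\sigma_s(X)$ is a martingale. ∎

## 6 Certificates for Replacing a Seed

Given an outcome of $\mathtt{Explore}(X,r)$ and a vertex $o$, define
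$$\Delta(o)=\max_{U\subseteq\{a_1,\dots,a_\ell\},\ |U|\le r}\ \Bigl|\mathbb P_s(o\leftrightarrow U)-\frac1\ell\sum_{i=1}^\ell\mathbb P_s(a_i\leftrightarrow U)\Bigr|.$$
This measures how far $o$ is from an average sampled terminal. We also account for clusters that contain several terminals but are likely to be missed by $r$ samples:
$$D(X,r)=\mathbb E\sum_{K:\,|K\cap X|\ge2}\min\Bigl\{\frac{|K\cap X|}{m},\frac1r\Bigr\},$$
where $K$ ranges over the clusters of $\omega$.

**Definition 6.1.** The *score* of $o$ against $X$ at scale $r$ is
$$\mathrm{score}(o,X,r)=\frac{\sigma(X)}{\Lambda}\Bigl(\frac5r+D(X,r)+2r^3\,\mathbb E\Delta(o)\Bigr).$$

### 6.1 A linear lower bound on values

The following lemma restates the triangular elimination behind Proposition 4.2 [Bla26, Gou26].

**Lemma 6.2.** *Let $F$ be a cluster function, and let $b_1,\dots,b_q$ satisfy $\mathbb P(b_j\nleftrightarrow B_{j-1})>0$ for all $j$. There are coefficients $0\le\beta_j\le\bar F(b_j)$ such that $L=\sum_j\beta_jh_j$ satisfies*
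$$\mathbb P(v\leftrightarrow B_j)\,\min_{i\le j}\bar F(b_i)\ \le\ L(v)\ \le\ \bar F(v)\qquad\text{for all }v\in V,\ j\in[q].$$

*Proof.* Define $L_0=0$, $\beta_j=\bar F(b_j)-L_{j-1}(b_j)$, and $L_j=L_{j-1}+\beta_jh_j$. By the hypothesis these quantities are continuous in the edge probabilities, so we may assume $0<p_e<1$. Triangularity gives $L_j(b_i)=\bar F(b_i)$ for $i\le j$.

We claim that the two inequalities hold with $L_j$ in place of $L$. This is clear for $v\in B_j$. Otherwise apply Proposition 4.2 to the list $b_1,\dots,b_j,v$. The last row of $H^{-1}$ annihilates the columns $h_1,\dots,h_j$, and hence it annihilates $L_j$. This means that $L_j(v)=\sum_{i\le j}c_i\bar F(b_i)$. The claim follows from the three conclusions of the proposition.

The upper bound for $L_{j-1}$ gives $\beta_j\ge0$. Consequently $0\le L_j\le L_q=L$ and $\beta_j\le\bar F(b_j)$. ∎

### 6.2 A small score allows replacement

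**Lemma 6.3.** *For every $o\in V$ and every $S\subseteq V$,*
$$\frac1m\sum_{x\in X}\mathrm{ov}(x,S)\le\mathrm{ov}(o,S)+\mathrm{score}(o,X,r)\,\Lambda.$$

*Proof.* Let $F=F_S$. Fix an outcome of the exploration and put $W=\sigma_s(X)$, so that $\bar F_s(a_i)\le W$ for all $i$. For a cluster $K$, let $n_K=|\{i:a_i\in K\}|$. Define
$$\Theta=\frac1r+2r^3\Delta(o)+\frac1\ell\sum_{i\in A}\mathbb E_sI_{a_i}+\mathbb E_s\sum_{K:\,|K\cap X|\ge2}\min\Bigl\{\frac{n_K}\ell,\frac1r\Bigr\}.$$
We first show that
$$\frac1\ell\sum_{i\in A}\bar F_s(a_i)-\bar F_s(o)\le W\Theta.\tag{8}$$

**Choosing the list.** Draw $r$ indices from $[\ell]$ uniformly and independently, and let $T$ be the set of their terminals. Scan $T$ by nonincreasing value $\bar F_s$. Keep a vertex if its $\mathbb P_s$-probability of being disconnected from all previously kept vertices is at least $r^{-2}$. Let $b_1,\dots,b_q$ be the kept vertices, and let $L$ be given by Lemma 6.2 for the measure $\mathbb P_s$.

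By (4), $h_j(o)$ differs from the average of $h_j(a_i)$ over $i\in[\ell]$ by at most $2r^2\Delta(o)$. Since $q\le r$, $\beta_j\le W$, and $L\ge0$,
$$\bar F_s(o)\ge L(o)\ge\frac1\ell\sum_{i\in A}L(a_i)-2r^3W\Delta(o).\tag{9}$$

Let $T_i$ consist of the vertices of $T$ with value at least $\bar F_s(a_i)$. The kept vertices of $T_i$ form a prefix $B_j$. Every other vertex of $T_i$ is disconnected from $B_j$ with probability less than $r^{-2}$. Hence $\mathbb P_s(a_i\nleftrightarrow B_j)\le\mathbb P_s(a_i\nleftrightarrow T_i)+1/r$, and Lemma 6.2 gives
$$L(a_i)\ge\bar F_s(a_i)-W\bigl(\mathbb P_s(a_i\nleftrightarrow T_i)+1/r\bigr).\tag{10}$$
If $T_i$ is empty, (10) holds because $L\ge0$.

**Averaging over $T$.** Fix a configuration and a cluster $K$ with $|K\cap X|\ge2$. Order its $n_K$ indices by nonincreasing value. If $i$ is in position $d$ and one of the first $d$ indices is drawn, then $a_i\leftrightarrow T_i$. So the expected number of these indices with $a_i\nleftrightarrow T_i$ is at most
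$$\sum_{d=1}^{n_K}(1-d/\ell)^r\le\min\{n_K,\ell/r\}.$$
Every terminal outside such clusters is lonely. Substituting (10) into (9) and averaging over $T$ proves (8).

**Averaging over the exploration.** The left side of (8) is also at most $W$. It is therefore at most
$$W\min\{1,\Theta\}\le\sigma(X)\,\Theta+|W-\sigma(X)|.\tag{11}$$
By (P2), the third term of $\Theta$ has expectation at most $3/r$. The samples $a_i$ are independent of $\omega$, so for a fixed cluster $K$ the mean of $n_K/\ell$ is $|K\cap X|/m$. By Jensen's inequality, the fourth term has expectation at most $D(X,r)$.

By (P3), the unsuccessful rounds satisfy
$$\mathbb E\,\frac1\ell\sum_{i\notin A}\bar F_s(a_i)\le\frac1m\sum_{x\in X}\mathbb E[I_xw(C_x)]\le\frac{\sigma(X)}m.$$
Take expectations in (11) and apply Lemma 5.2 to obtain
$$\frac1m\sum_{x\in X}\bar F(x)-\bar F(o)\le\sigma(X)\Bigl(\frac4r+D(X,r)+2r^3\mathbb E\Delta(o)+\frac{1+10r^{11}}m\Bigr).$$
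The last fraction is at most $1/r$. ∎

### 6.3 Homogeneous sets

We now fix the parameters:
$$\alpha=\frac{\varepsilon}{10k},\quad\tau_0=\frac{\alpha^4}{64k^2},\quad z=\Bigl\lceil\frac{14}{\alpha\tau_0}\Bigr\rceil,\quad r_1=z,\quad r_{j+1}=r_j^{100r_j},\quad M=r_{z+1}.$$
Assume that the table has error at most $1/M$, so that it is valid at each of the scales $r_1,\dots,r_z$. For $t\in[0,1]$, a set $Y$ of $2M$ vertices is *$t$-homogeneous* if $t\le\tau(u,v)\le t+1/M$ for all distinct $u,v\in Y$.

**Lemma 6.4** (Weakly connected sets). *If $Y$ is $t$-homogeneous with $t<\tau_0$, then every $S$ with $|S|\le k$ satisfies*
$$\frac1{|Y|}\sum_{y\in Y}\mathrm{ov}(y,S)\le\alpha\Lambda.$$

*Proof.* Distinct $y,y'\in Y$ have $\tau(y,y')\le2\tau_0$. By Proposition 4.1 and Cauchy–Schwarz,
$$\mathrm{ov}(y,\{y'\})\le4\sqrt{\tau_0}\sum_uw(u)\sqrt{\tau(u,y)\tau(u,y')}\le4\sqrt{\tau_0}\,\Lambda.$$
Let $\phi_Y$ be the average of $\phi(y)$ over $Y$. By (3),
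$$\|\phi_Y\|_w^2\le\bigl(4\sqrt{\tau_0}+1/|Y|\bigr)\Lambda\le\alpha^2\Lambda/k,\qquad\|\phi(S)\|_w^2\le k\Lambda.$$
The average overlap equals $\langle\phi_Y,\phi(S)\rangle_w$, which is thus at most $\alpha\Lambda$. ∎

**Lemma 6.5** (Well connected sets). *Let $Y$ be $t$-homogeneous with $t\ge\tau_0$, and partition it into two sets $Y_1,Y_2$ of size $M$. There are $j\in[z]$, a set $X\subseteq Y_1$ of size $r_{j+1}$, and a vertex $o\in Y_2$ with $\mathrm{score}(o,X,r_j)\le\alpha$.*

*Proof.* **Choosing the scale.** Let $X_j$ be a uniformly random subset of $Y_1$ of size $r_{j+1}$. Fix a configuration and a cluster $K$ with $\zeta=|K\cap Y_1|/M>0$. The variable $\nu=|K\cap X_j|$ satisfies
$$\mathbb E\nu=r_{j+1}\zeta,\qquad\mathbb E\bigl[\nu\mathbf 1[\nu\ge2]\bigr]\le\mathbb E[\nu(\nu-1)]\le r_{j+1}^2\zeta^2.$$
So the expected contribution of $K$ to the sum defining $D(X_j,r_j)$ is at most
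$$\zeta\cdot\min\{1/(r_j\zeta),\ 1,\ r_{j+1}\zeta\}.$$
We sum this minimum over $j$, using $r_{j+1}\ge2r_j$. The indices with $r_j\zeta\ge1$ contribute at most $2$, and so do those with $r_{j+1}\zeta\le1$. At most one index remains, so the sum is at most $5$.

The fractions $\zeta$ of all clusters sum to one, and hence $\sum_j\mathbb E\,D(X_j,r_j)\le5$. Fix $j$ and $X$ with $D(X,r_j)\le5/z$. Write $r=r_j$ and $m=r_{j+1}\le M$.

**Choosing the vertex.** Run $\mathtt{Explore}(X,r)$ and take cluster vectors with respect to $\mathbb P_s$. Let $\phi'$ be the average of $\phi(o)$ over $o\in Y_2$, and $\phi''$ the average of $\phi(a_i)$ over $i\in[\ell]$. Put $y_{o,U}=\langle\phi(o)-\phi',\phi(U)\rangle$. By (2),
$$\Delta(o)\le\sqrt r\,\|\phi'-\phi''\|+\max_U|y_{o,U}|.\tag{12}$$

For the first term, expand the squared norm. Given the samples, $\tau_s$ has expectation $\tau$. Since $X$ and $Y_2$ are disjoint, homogeneity yields
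$$\mathbb E\|\phi'-\phi''\|^2\le\Bigl(t+\frac2M\Bigr)+\Bigl(t+\frac1M+\frac1\ell+\frac1m\Bigr)-2t\le\frac2\ell.$$
So the first term has expectation at most $\sqrt{2r/\ell}\le r^{-4}$.

For the second term, let $\eta_s$ be the average of $|\tau_s(o,o')-t|$ over $(o,o')\in Y_2^2$. By Lemma 5.2,
$$\mathbb E\eta_s\le\frac2M+\frac{4r^{11}}{\sqrt m}\le r^{-40r}.$$
Fix the outcome and $U$, and let $y$ be the vector with entries $y_o=y_{o,U}$ for $o\in Y_2$. These entries sum to zero. Hence
$$\|y\|^4=\Bigl\langle\sum_oy_o\phi(o),\phi(U)\Bigr\rangle^2\le r\sum_{o,o'}y_oy_{o'}\bigl(\tau_s(o,o')-t\bigr)\le r\,\|y\|^2M\sqrt{\eta_s}.$$
The last step uses Cauchy–Schwarz and $|\tau_s-t|\le1$. It follows that $\frac1M\sum_oy_{o,U}^2\le r\sqrt{\eta_s}$.

There are at most $(\ell+1)^r\le r^{11r}$ choices of $U$, so
$$\mathbb E\,\frac1M\sum_{o\in Y_2}\max_Uy_{o,U}^2\le r^{11r+1-20r}\le r^{-8}.$$
By (12), some $o\in Y_2$ therefore has $\mathbb E\Delta(o)\le2r^{-4}$.

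Corollary 4.3 gives $\sigma(X)\le\Lambda/\tau_0$. Since $r\ge z$,
$$\mathrm{score}(o,X,r)\le\frac1{\tau_0}\Bigl(\frac5r+\frac5z+\frac4r\Bigr)\le\frac{14}{\tau_0z}\le\alpha.\qquad∎$$

## 7 The Approximation Scheme

### 7.1 Description of the algorithm

Let $N=M^{2M^2}$. By the standard multicolor Ramsey bound, every coloring of the pairs of an $N$-element set with $M$ colors has a monochromatic subset of size $2M$.

> **Algorithm** $\mathtt{Alg\text{-}Influence}$
>
> 1. Build a table $\mathrm{est}$ with error at most $\xi=\alpha/(8M^4)$.
> 2. Estimate each $\sigma(\{v\})$ within $\alpha\Lambda$, and sort $V$ by nonincreasing estimate.
> 3. Set $R=\emptyset$. Scan the vertices $o$ in this order, stopping if $|R|=N$:
>    - For every $j\in[z]$ and every $X\subseteq R$ of size $r_{j+1}$, estimate $\mathrm{score}(o,X,r_j)$ within $\alpha$.
>    - If some estimate is at most $2\alpha$, discard $o$. Otherwise add $o$ to $R$.
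> 4. Estimate $\sigma(S)$ within $\alpha\Lambda$ for every $S\subseteq R$ with $|S|\le k$. Return $R$ and a set with the largest estimate.

### 7.2 Algorithm analysis

**Lemma 7.1.** *Suppose that the table and all estimates have the stated accuracy. For every $o\notin R$ and every $S\subseteq V$ with $|S|\le k$, some $x\in R$ satisfies*
$$\sigma(S\cup\{x\})\ge\sigma(S\cup\{o\})-5\alpha\Lambda.$$

*Proof.* Every vertex $x$ that precedes $o$ has $\sigma(\{x\})\ge\sigma(\{o\})-2\alpha\Lambda$. By (1), it suffices to find such an $x\in R$ with $\mathrm{ov}(x,S)\le\mathrm{ov}(o,S)+3\alpha\Lambda$.

**Case A: $o$ was discarded.** Its score against some set $X$ of earlier vertices of $R$ is at most $3\alpha$. Lemma 6.3 supplies $x\in X$.

**Case B: $o$ was never scanned.** Then $|R|=N$, and all of $R$ precedes $o$. Divide $[0,1]$ into $M$ equal intervals, and color each pair in $R$ by an interval containing its connection probability. Ramsey's theorem gives a $t$-homogeneous set $Y\subseteq R$.

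Suppose $t\ge\tau_0$. Apply Lemma 6.5 with $Y_1$ the first $M$ vertices of $Y$ in the scanning order. Some $o'\in Y_2$ has score at most $\alpha$ against a subset of $Y_1$. That subset was already in $R$ when $o'$ was scanned, so $o'$ was discarded. This contradicts $o'\in R$.

Hence $t<\tau_0$, and Lemma 6.4 supplies $x\in Y$ with $\mathrm{ov}(x,S)\le\alpha\Lambda$. ∎

*Proof of Theorem 1.1.*

**Approximation analysis.** Assume the hypothesis of Lemma 7.1. Start from an optimal solution, and replace its vertices outside $R$ one at a time using that lemma. This produces a subset of $R$ of size at most $k$ and influence at least $\mathsf{OPT}-5k\alpha\Lambda$. Step 4 loses at most another $2\alpha\Lambda$. The total loss is at most $7k\alpha\Lambda\le\varepsilon\,\mathsf{OPT}$.

**Probability analysis.** To build the table, draw $O((|E|+n)/\xi^2)$ independent configurations. Let $\mathrm{est}(s,v,U)$ be the fraction of them in which $v\leftrightarrow U$ after the edges declared by $s$ are overwritten. Entries are computed on demand. There are at most $3^{|E|}n2^n$ of them. By Hoeffding's inequality and a union bound, all have error at most $\xi$ with probability at least $0.99$.

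Fix such a table. All scores are now well-defined numbers, and all further samples are fresh. Given an outcome of $\mathtt{Explore}$, the table determines $\Delta(o)$ within $2\xi$. Since $\sigma(X)/\Lambda\le M$ and $r\le M$, this perturbs a score by at most $4M^4\xi=\alpha/2$.

Each remaining quantity is the mean of a variable that we can sample. The variables for $D$ and $\Delta$ lie in $[0,1]$. Those for influences, including the single-vertex influences that determine $\Lambda$, lie in $[0,n\Lambda]$. It suffices to estimate each mean within a $1/\mathrm{poly}(n,M)$ fraction of its range. The algorithm makes at most $nN^{O(M)}$ estimates, since $k,z\le M$. So $\mathrm{poly}(n,N)$ samples for each make all of them accurate with probability at least $0.99$.

**Running time.** One sample takes time $N^{O(M)}\|G\|^{O(1)}$, including a run of $\mathtt{Explore}$ and the enumeration of the sets $U$. The total time is of the same form. Finally, $M$ is bounded by a tower of exponentials of height $O(z)=O(k^7/\varepsilon^5)$. ∎

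## 8 Conclusion

With the number of seeds as the parameter, the approximation threshold of the independent cascade model is $1-1/e$ on directed graphs (under Gap-ETH) and $1$ on undirected graphs. In the undirected case, a bounded set of candidates can stand in for every other vertex, whatever the remaining seeds are.

Two questions remain open.

1. Can the dependence on the parameters be reduced to $2^{\mathrm{poly}(k/\varepsilon)}$? Our tower comes from combining the choice of scale with the union bound over $U$ in Lemma 6.5.
2. What is the best polynomial-time ratio on undirected graphs when $k$ is unbounded?

## A Appendix: Related Work

The ratio $1-1/e-\varepsilon$ is now achievable in nearly linear time for every budget [Sed26, Zha26]. Schoenebeck, Tao, and Yu [STY20] analyze greedy on undirected graphs in the linear threshold model. With deterministic thresholds, the problem is strongly inapproximable even in FPT time [BCNS13].

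De Azevedo and Hennebelle [dAH26] use percolation to bound adaptivity gaps on undirected graphs. They report gaps in the proof of an inequality in [KL14] and establish it with a weaker constant. Our proofs do not use that inequality.

Kozma and Nitzan [KN24] introduced their conjecture as a route to the absence of percolation at criticality on $\mathbb Z^d$. The first proofs were produced by AI systems, and [Bla26, Gou26] give expositions and the history. Those proofs also express covariances through the loss caused by deleting a cluster, a device we use in (7).
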